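\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newenvironment{pf}{\paragraph{{\sc Proof}}}{\qed\par\medskip}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gk}{\mathfrak{k}}
\newcommand{\gs}{\mathfrak{s}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RY}{\mathcal{R}}
\newcommand{\RU}{\mathscr{R}}
\newcommand{\bfI}{\mathbf{I}}
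\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Yhg}{Y_\hbar(\g)}
\newcommand{\hloop}{U_\hbar(L\g)}
\newcommand{\Ytwo}{\wh{Y^{\otimes 2}}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\aand}{\qquad\text{and}\qquad}
\newcommand{\fd}{finite--dimensional }

\begin{document}

\title[Yangians, quantum loop algebras and twists]
{Yangians, quantum loop algebras and Drinfeld twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gautam and Toledano Laredo constructed an algebra isomorphism $\Phi$ between completions of the quantum loop algebra and of the Yangian of a complex simple Lie algebra. We prove that $\Phi$ is an isomorphism of Hopf algebras, for the standard coproducts, once the Yangian is twisted by a uniquely determined element $J$. This twist carries the rational universal $R$--matrix to the trigonometric one. We also prove that $\Phi$ is determined by its classical limit, up to conjugation and translation. For transcendental $q$, we deduce a tensor equivalence between the categories of \fd representations with integral spectral parameters.
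\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

The Yangian $Y=\Yhg$ and the quantum loop algebra $\U=\hloop$ of a complex simple Lie algebra $\g$ are Hopf algebras which deform the enveloping algebras of $\g[u]$ and $\g[z,z^{-1}]$. The substitution $z=e^u$ identifies the completions of these Lie algebras at $u=0$ and $z=1$. Gautam and Toledano Laredo quantised it in \cite{GTL1}. They gave an explicit algebra homomorphism
\[\Phi:\U\longrightarrow\wh{Y}\]
into the graded completion of $Y$, and proved that it extends to an isomorphism on the completion $\wh{\U}$ of $\U$ at $\hbar=0$, $z=1$. This paper determines the effect of $\Phi$ on coproducts and $R$--matrices.

\subsection{}\label{ss:known}

Denote the standard coproducts of $Y$ and $\U$ by $\Delta$ and $\Delta_U$. No quantisation of $z=e^u$ can intertwine them, because the cobracket of $\g[u]$ vanishes on $\g$ and that of $\g[z,z^{-1}]$ does not. One may ask instead whether they are conjugate. The closest results in this direction concern \fd representations, for a numerical $\hbar\notin\Q$.
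\begin{enumerate}
\item An analytic version $\Gamma$ of the pull--back by $\Phi$ identifies an explicit category of representations of the Yangian with that of the quantum loop algebra \cite{GTL2}.
\item The functor $\Gamma$ has a tensor structure for the deformed \emph{Drinfeld} coproducts, which is meromorphic in a spectral parameter $s$ \cite{GTL3}.
\item The Drinfeld and standard coproducts are conjugate under the lower triangular part of the $R$--matrix \cite{GTLW}. Together with (2), this gives a meromorphic tensor structure on $\Gamma$ for the standard coproducts.
\end{enumerate}
The triangular factors in (3) may have poles at $s=0$. It is conjectured in \cite[\S 2.13]{GTL3} that these cancel, so that one obtains a tensor structure in the ordinary sense. We know of no earlier proof of this statement, or of its counterpart for a formal $\hbar$.

\subsection{}\label{th:main}

Our main result establishes the formal counterpart, at the level of the algebras themselves. Let $\tau_s$ be the translation automorphism of $Y$, $\eps$ its counit, and $\Omega\in\g\otimes\g$ the Casimir tensor. Let $\RY(s)$ and $\RU(\zeta)$ be the universal $R$--matrices of $Y$ and $\U$, and $r(z_1,z_2)$ the trigonometric $r$--matrix \eqref{eq:r}.

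\begin{thm}
There is a unique element $J\in 1+\hbar\,\Ytwo$ such that $(\eps\otimes\eps)(J)=1$ and
\begin{equation}\label{eq:main}
(\Phi\otimes\Phi)(\Delta_U(a))=J\cdot\Delta(\Phi(a))\cdot J^{-1}
\end{equation}
for any $a\in\U$. It has the following properties.
\begin{enumerate}
\item $J$ is a Drinfeld twist, that is $(\eps\otimes\id)(J)=1=(\id\otimes\eps)(J)$ and
\[J_{12}\cdot(\Delta\otimes\id)(J)=J_{23}\cdot(\id\otimes\Delta)(J)\]
Thus, $\Phi$ induces an isomorphism of topological Hopf algebras from $\wh{\U}$ onto the twist of $\wh{Y}$ by $J$.
\item $J$ has weight zero, and is fixed by $\tau_s\otimes\tau_s$.
\item $\displaystyle{\frac{J^{21}-J}{\hbar}=r(e^{u_1},e^{u_2})-\frac{\Omega}{u_1-u_2}\mod\hbar}$.
\item Every homogeneous component of $(\Phi\otimes\Phi)(\RU(\zeta))$ is a rational function of $\zeta$. If $J(s)=(\tau_s\otimes\id)(J)$, then
\[(\Phi\otimes\Phi)(\RU(\zeta))\big|_{\zeta=e^s}=J(-s)^{21}\cdot\RY(s)\cdot J(s)^{-1}\]
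\end{enumerate}
\end{thm}

\noindent
The theorem holds for semisimple $\g$ as well, as explained in \ref{ss:semisimple}.

\subsection{}

The same method strengthens the uniqueness theorem of \cite[\S 5]{GTL1}, which applies to homomorphisms given by formulae of a prescribed shape. We show that \emph{any} homomorphism $\U\to\wh{Y}$ with the same classical limit as $\Phi$ differs from it by a translation and an inner automorphism (Theorem \ref{th:unique}).

\subsection{}\label{th:cat}

Theorem \ref{th:main} also has a consequence for numerical parameters. Let $\CC_Y$ be the category of \fd representations of $Y/(\hbar-1)Y$ whose composition factors have Drinfeld polynomials with roots in $\frac12\Z$. For $q\in\C^\times$, let $\CC_q$ be the category of \fd type 1 representations of $U_q(L\g)$ defined in the same way, with roots in $q^\Z$.

\begin{thm}
If $q$ is transcendental, there is a $\C$--linear equivalence of tensor categories $\CC_Y\to\CC_q$, for the standard coproducts, which preserves $\g$--characters.
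\end{thm}

\noindent
This equivalence depends on the choice of a field isomorphism. Our twist is obtained recursively, and we do not prove that it converges. In particular, we do not settle the conjecture recalled in \ref{ss:known} for the functor $\Gamma$ itself.

\subsection{}

The classical limit of Theorem \ref{th:main} is well known: near $u_1=u_2$, the trigonometric and rational $r$--matrices differ by a regular term, and so define twist equivalent Lie bialgebra structures on $\g[[u]]$ (see, e.g., \cite{AMSZ}). Classical twists can be quantised by a theorem of Halbout \cite{Hal}, but this does not identify the resulting Hopf algebra with $\wh{\U}$. Drinfeld's uniqueness theorem for the Yangian \cite{Dr1}, a proof of which was given by Gautam--Wendlandt--Xu \cite{GWX}, does not do so either, since it concerns graded quantisations.

We prove instead that the algebra homomorphism $\Delta$ is rigid: every homogeneous infinitesimal deformation of it which respects the counit is inner (Theorem \ref{th:der}). The corresponding statement for $U(\g[u])$ is false, since the cobracket and its multiples by polynomials are outer. We show that these are the only exceptions, and that none of them survives quantisation.

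\subsection{Outline of the paper}

Section \ref{se:defs} collects the properties of $Y$, $\U$ and $\Phi$ which we use. In Section \ref{se:cohomology}, we compute the first cohomology of $\g[u]$ with coefficients in tensor powers of the adjoint representation, and in Section \ref{se:der} we deduce the rigidity of $\Delta$. The twist is constructed in Section \ref{se:twist}, which also contains the uniqueness theorem for $\Phi$. Section \ref{se:R} deals with $R$--matrices, and Section \ref{se:cat} with \fd representations.

\section{Yangians and quantum loop algebras}\label{se:defs}

\subsection{}

Normalise the invariant form of $\g$ so that short roots have squared length $2$. Let $\h$ be a Cartan subalgebra, $\{\alpha_i\}_{i\in\bfI}$ the simple roots, $d_i=(\alpha_i,\alpha_i)/2$, and $t_i\in\h$ the vector dual to $\alpha_i$. For each positive root $\beta$, fix $x^\pm_\beta\in\g_{\pm\beta}$ with $(x^+_\beta,x^-_\beta)=1$, and set $x_i^\pm=x^\pm_{\alpha_i}$. We abbreviate $y\otimes1+1\otimes y$ to $\Box(y)$.

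Set $\ga=\g[u]$, and identify $\ga^{\otimes k}$ with $\g^{\otimes k}[u_1,\ldots,u_k]$. If $x^{(j)}$ denotes $\ad(x)$ acting on the $j$th factor, the adjoint action of $\ga$ is given by
\[(xf)\cdot m=\sum_j f(u_j)\,x^{(j)}m\qquad(x\in\g,\ f\in\C[u])\]
The same formula will be used when $m$ has rational coefficients.

\subsection{The Yangian \cite{Dr1,Dr3}}\label{ss:Y}

The $\C[\hbar]$--algebra $Y$ has generators $\{\xi_{i,r},x^\pm_{i,r}\}_{i\in\bfI,r\in\N}$, whose relations are listed in \cite[\S 2.4]{GTL1}. It is graded by $\deg\xi_{i,r}=\deg x^\pm_{i,r}=r$ and $\deg\hbar=1$. Tensor powers of $Y$ are taken over $\C[\hbar]$. Define $t_{i,r}\in Y_r$ by
\[\hbar\sum_{r\geq0}t_{i,r}w^{-r-1}=\log\xi_i(w),\qquad
\xi_i(w)=1+\hbar\sum_{r\geq0}\xi_{i,r}w^{-r-1}\]
We shall only need the following facts (see \cite{Lev,GNW,GTLW}).
\begin{itemize}
\item[(a)] $Y$ is free over $\C[\hbar]$, and $Y/\hbar Y=U\ga$, with $\xi_{i,r}$ and $x^\pm_{i,r}$ reducing to $t_iu^r$ and $x_i^\pm u^r$. In particular, $Y_0=U\g$.
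\item[(b)] The $\xi_{i,r}$ commute, $[x^+_{i,r},x^-_{i,r'}]=\xi_{i,r+r'}$, and
\[[t_{i,0},x^\pm_{i,r}]=\pm2d_ix^\pm_{i,r}\qquad\qquad[t_{i,1},x^\pm_{i,r}]=\pm2d_ix^\pm_{i,r+1}\]
Hence $Y$ is generated by $\g$ and the elements $t_{i,1}$.
\item[(c)] $Y$ is a graded Hopf algebra. Its counit $\eps$ kills the generators, the elements of $\g$ are primitive, and
\[\Delta(t_{i,1})=\Box(t_{i,1})-\hbar\sum_{\beta>0}(\beta,\alpha_i)\,x^-_\beta\otimes x^+_\beta\]
The reduction of $\hbar^{-1}(\Delta-\Delta^\op)$ mod $\hbar$ is given on $\ga$ by
\[\delta(X)=X\cdot\frac{\Omega}{u_1-u_2}\]
so that $\delta(x)=0$ and $\delta(xu)=[x\otimes1,\Omega]$ for $x\in\g$.
\item[(d)] There is a derivation $\partial$ of $Y$ such that $\partial(y_r)=ry_{r-1}$, for $y=\xi_i,t_i,x_i^\pm$. It satisfies $\eps\circ\partial=0$ and $\Delta\circ\partial=\Box(\partial)\circ\Delta$. We set $\tau_s=e^{s\partial}$.
\end{itemize}

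Let $I=\operatorname{Ker}\eps$, and let $\ol{I}=I/\hbar I$ be the augmentation ideal of $U\ga$. The ideal $I\otimes I$ of $Y^{\otimes2}$ is the common kernel of $\eps\otimes\id$ and $\id\otimes\eps$.

We denote by $\wh{Y^{\otimes n}}$ the product of the homogeneous components of $Y^{\otimes n}$, filtered by the ideals $\wh{Y^{\otimes n}}_{\geq m}$ of elements with no component of degree less than $m$. Density and continuity refer to this filtration.

\subsection{The quantum loop algebra \cite{Dr2,Dr3}}\label{ss:U}

Set $q=e^{\hbar/2}$ and $q_i=q^{d_i}$. The algebra $\U$ is a flat deformation of $U(\g[z,z^{-1}])$ over $\C[[\hbar]]$, with topological generators $\{E_{i,k},F_{i,k},H_{i,k}\}_{i\in\bfI,k\in\Z}$ \cite[\S 2.3]{GTL1}. Let $\dd$ be the derivation which multiplies each of these by $k$.

By \cite{Dr3,Beck}, $\U$ is also the Drinfeld--Jimbo algebra of the untwisted affine Cartan matrix of $\g$, with the central element set to zero. Its Chevalley generators $\{E_a,F_a,H_a\}_{a\in\bfI\sqcup\{0\}}$ coincide with $E_{i,0},F_{i,0},H_{i,0}$ for $a=i\in\bfI$, while $\dd E_0=E_0$ and $\dd F_0=-F_0$. The standard coproduct is given by $\Delta_U(H_a)=\Box(H_a)$ and
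\[\Delta_U(E_a)=E_a\otimes1+q^{d_aH_a}\otimes E_a\qquad\quad
\Delta_U(F_a)=F_a\otimes q^{-d_aH_a}+1\otimes F_a\]
It satisfies $\Delta_U\circ\dd=\Box(\dd)\circ\Delta_U$, and its counit $\eps_U$ kills the loop generators. Evaluation on the Chevalley generators shows that $\hbar^{-1}(\Delta_U-\Delta_U^\op)$ reduces on $\g[z,z^{-1}]$ to $X\mapsto X\cdot r(z_1,z_2)$, where
\begin{equation}\label{eq:r}
r(z_1,z_2)=\frac12\,\frac{z_1+z_2}{z_1-z_2}\,\Omega+\frac12\sum_{\beta>0}\left(x^-_\beta\otimes x^+_\beta-x^+_\beta\otimes x^-_\beta\right)
\end{equation}
Note that
\begin{equation}\label{eq:rho}
\rho=r(e^{u_1},e^{u_2})-\frac{\Omega}{u_1-u_2}\in(\g\otimes\g)[[u_1-u_2]]
\end{equation}

\subsection{The homomorphism $\Phi$}\label{th:GTL}

Set $B_i(v)=\hbar\sum_{r\geq0}t_{i,r}v^r/r!$ and $G(v)=\log\left(v/(e^{v/2}-e^{-v/2})\right)$. Define $g^{(k)}_{i,m}\in\wh{Y}$ by
\[\sum_{m\geq0}g^{(k)}_{i,m}v^m=e^{kv}g_i(v),\qquad
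g_i(v)=\left(\frac{\hbar}{q_i-q_i^{-1}}\right)^{1/2}\exp\left(-\tfrac12B_i(-\partial_v)G'(v)\right)\]
Let $\K$ be the kernel of the map $\U\to U\g$ which sets $\hbar=0$ and $z=1$, and $\wh{\U}$ the $\K$--adic completion of $\U$.

\begin{thm}[{\cite[Thms. 1.4, 6.2, Props. 6.1, 6.5]{GTL1}}]
There is an algebra homomorphism $\Phi:\U\to\wh{Y}$ such that $\Phi(H_{i,0})=d_i^{-1}t_{i,0}$, $\Phi(H_{i,k})=B_i(k)/(q_i-q_i^{-1})$ for $k\neq0$, and
\[\Phi(E_{i,k})=\sum_{m\geq0}g^{(k)}_{i,m}x^+_{i,m}\qquad\qquad
\Phi(F_{i,k})=\sum_{m\geq0}g^{(k)}_{i,m}x^-_{i,m}\]
Its reduction mod $\hbar$ maps $xz^k$ to $xe^{ku}$. It induces isomorphisms $\U/\K^m\to Y/Y_{\geq m}$ for all $m$, and it exponentiates the roots of Drinfeld polynomials.
\end{thm}

\subsection{}\label{le:equivariance}

\begin{lem}
We have $\eps\circ\Phi=\eps_U$ and $\partial\circ\Phi=\Phi\circ\dd$.
\end{lem}
\begin{pf}
Both identities can be checked on generators, and the first is then clear. Since $\partial B_i(v)=vB_i(v)$, the second holds on $H_{i,k}$, and $(\partial+\partial_v)g_i(v)=0$. The element $\partial\Phi(E_{i,k})$ is obtained by substituting $x^+_{i,m}$ for $v^m$ in $(\partial+\partial_v)(e^{kv}g_i(v))=ke^{kv}g_i(v)$, and is therefore $k\Phi(E_{i,k})$. The same applies to $F_{i,k}$.
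\end{pf}

\section{Cohomology of the current algebra}\label{se:cohomology}

In this section, we determine the $1$--cocycles of $\ga$ with values in $\ga^{\otimes k}$. Over the field of rational functions, this amounts to a known vanishing of extensions between evaluation modules \cite{FiM,Ko}, whose short proof we include. The remaining point is to control denominators.

\subsection{}\label{le:poles}

Let $A$ be a commutative $\C$--algebra without zero divisors, $\Bbbk$ its fraction field, and $z_1,\ldots,z_k\in A$ distinct elements, where $k\geq1$. Let $\g[z]$ act on $\g^{\otimes k}\otimes\Bbbk$ by $xf\mapsto\sum_jf(z_j)x^{(j)}$, and set $P_j=\prod_{l\neq j}(z_j-z_l)$.

\begin{lem}
Let $m\in\g^{\otimes k}\otimes\Bbbk$.
\begin{enumerate}
\item If $X\cdot m\in\g^{\otimes k}\otimes A$ for all $X\in\g[z]$, then $P_jm\in\g^{\otimes k}\otimes A$ for all $j$.
\item If $X\cdot m=0$ for all $X\in\g[z]$, then $m=0$.
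\end{enumerate}
\end{lem}
\begin{pf}
Expanding $\prod_{l\neq j}(z-z_l)$ in powers of $z$ expresses $P_jx^{(j)}m$ as an $A$--linear combination of the vectors $(xz^n)\cdot m$. Thus, $P_jx^{(j)}m$ lies in $\g^{\otimes k}\otimes A$ in case (1), and vanishes in case (2). Both claims follow because the Casimir operator of the $j$th copy of $\g$ acts by a non--zero scalar.
\end{pf}

\subsection{}\label{pr:H1}

For $n\in\N$, define a cocycle $\delta_n:\ga\to\ga^{\otimes2}$ of degree $n-1$ by
\[\delta_n(X)=X\cdot\frac{(u_1+u_2)^n\,\Omega}{u_1-u_2}\]
It takes polynomial values since $\Omega$ is invariant. These values are antisymmetric, and $\delta_0=\delta$.

\begin{prop}
Let $c:\ga\to\ga^{\otimes k}$ be a $1$--cocycle. Up to a coboundary,
\begin{enumerate}
\item $c=f(u)\partial_u$ for some polynomial $f$, if $k=1$;
\item $c$ is a linear combination of the $\delta_n$, if $k=2$;
\item $c=0$, if $k=0$ or $k\geq3$.
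\end{enumerate}
\end{prop}
\begin{pf}
The case $k=0$ holds because $\ga$ is perfect. If $k=1$, Whitehead's lemma allows us to assume that $c(\g)=0$. Then $c$ is $\g$--equivariant, and Schur's lemma gives $c(xu)=xf(u)$ for some $f$. The derivations $c$ and $f\partial_u$ agree on $\g\oplus\g u$, which generates $\ga$.

Assume that $k\geq2$, and set $\Bbbk=\C(u_1,\ldots,u_k)$ and $M=\g^{\otimes k}\otimes\Bbbk$. Extend $c$ to a $\Bbbk$--linear cocycle $\g\otimes\Bbbk[u]\to M$. Let $p=\prod_j(u-u_j)$ and $\gk=\g\otimes p\,\Bbbk[u]$. The ideal $\gk$ acts trivially on $M$, and the quotient by it is the semisimple Lie algebra $\gs=(\g\otimes\Bbbk)^{\oplus k}$. By the cocycle identity, $c$ restricts to a map of $\gs$--modules
\[\gk/[\gk,\gk]=\g\otimes(p)/(p^2)\longrightarrow M\]
The source is the adjoint representation of $\gs$. Each of its simple summands is killed by one of the ideals $\g\otimes\Bbbk$ of $\gs$, because $k\geq2$, whereas no non--zero vector of $M$ is. Hence $c(\gk)=0$. Whitehead's lemma for $\gs$ now yields $m\in M$ such that $c(X)=X\cdot m$.

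By Lemma \ref{le:poles}, $P_jm$ is a polynomial for all $j$. If $k\geq3$, the $P_j$ have no common factor, so that $m\in\ga^{\otimes k}$ and $c$ is a coboundary. If $k=2$, then $m=m_0/(u_1-u_2)$ with $m_0$ a polynomial. Since $x\cdot m$ is a polynomial for $x\in\g$, the restriction of $m_0$ to $u_1=u_2$ is $\g$--invariant. Therefore $m_0\equiv f(u_1+u_2)\Omega$ mod $u_1-u_2$, for some polynomial $f$, which proves (2).
\end{pf}

\subsection{}\label{co:H1}

\begin{cor}\hfill
\begin{enumerate}
\item The only $\ga$--invariants in $(U\ga)^{\otimes n}$ are the scalars.
\item A cocycle $\ga\to U\ga$ of degree $d\geq-1$ is the sum of a multiple of $u^{d+1}\partial_u$ and of the coboundary of an element of degree $d$.
\item A cocycle $\ga\to\ol{I}\otimes\ol{I}$ of degree $d\geq-1$ is the sum of a multiple of $\delta_{d+1}$ and of the coboundary of an element of $\ol{I}\otimes\ol{I}$ of degree $d$.
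\end{enumerate}
\end{cor}
\begin{pf}
Symmetrisation identifies the graded $\ga$--modules $U\ga$ and $\ol{I}$ with $\bigoplus_{p\geq0}S^p\ga$ and $\bigoplus_{p\geq1}S^p\ga$, and $S^p\ga$ is a direct summand of $\ga^{\otimes p}$. Thus (1) follows from Lemma \ref{le:poles}. Since $\ga$ is finitely generated, a cocycle has finitely many non--zero components in these decompositions, and Proposition \ref{pr:H1} applies to each of them. The summand $S^2\ga$ does not contribute to (2), because the $\delta_n$ are antisymmetric. In (3), only $S^1\ga\otimes S^1\ga$ contributes. Finally, take homogeneous parts of degree $d$.
\end{pf}

\section{Derivations of the Yangian}\label{se:der}

The aim of this section is to show that, with the exception of $\partial_u$, the outer cocycles found above cannot be quantised.

\subsection{}\label{th:der}

By a \emph{$\Delta$--derivation} we mean a $\C[\hbar]$--linear map $D:Y\to Y^{\otimes2}$ such that
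\[D(yy')=D(y)\Delta(y')+\Delta(y)D(y')\]
Derivations of $Y$ are also assumed to be $\C[\hbar]$--linear. In either case, reducing $D$ mod $\hbar$ and restricting to $\ga$ gives a $1$--cocycle $\ol{D}$, which vanishes if, and only if, $D$ is divisible by $\hbar$. Since $Y$ is generated in degrees $0$ and $1$, there is no non--zero $D$ of degree less than $-1$.

\begin{thm}\hfill
\begin{enumerate}
\item Any $\Delta$--derivation of degree $d$ with values in $I\otimes I$ is of the form $y\mapsto[\Delta(y),m]$, with $m\in(I\otimes I)_d$.
\item Any derivation of $Y$ of degree $d\geq-1$ is of the form $y\mapsto c\,\hbar^{d+1}\partial(y)+[y,m]$, with $c\in\C$ and $m\in Y_d$.
\end{enumerate}
\end{thm}

\noindent
The proof occupies \ref{le:triple}--\ref{ss:der 2}.

\subsection{}\label{le:triple}

We begin with a computation in $U\g^{\otimes2}$. For $x\in\g$, set $b(x)=[x\otimes1,\Omega]$.

\begin{lem}
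For any $i\in\bfI$, $[b(t_i),[b(x_i^+),b(x_i^-)]]\neq0$.
\end{lem}
\begin{pf}
Let $e,h,f$ be the standard triple proportional to $x_i^+,t_i,x_i^-$. Consider the simple $\g$--modules with highest weights $2\omega_i$ and $\omega_i$, where $\omega_i$ is the $i$th fundamental weight. Their highest weight vectors generate modules $V$ and $W$ over this triple, of dimensions $3$ and $2$. Both are killed by $x^+_\beta$ for $\beta\neq\alpha_i$, and $\operatorname{Ker}\alpha_i\subset\h$ acts on them by scalars. Hence $\Omega$ preserves $V\otimes W$, and acts on it as a scalar plus $d_i\Omega'$, where
\[\Omega'=e\otimes f+f\otimes e+\tfrac12h\otimes h\]
Up to the factor $d_i$, the elements $b(e),b(f),b(h)$ therefore act as
\[b_e=h\otimes e-e\otimes h\qquad b_f=f\otimes h-h\otimes f\qquad b_h=2(e\otimes f-f\otimes e)\]
Using $he=e(h+2)$ and $hf=f(h-2)$, we find
\[[b_e,b_f]=-2(f\otimes e)\Box(h)-h^2\otimes h-h\otimes h^2-2(e\otimes f)\Box(h)=-2\,\Omega'\,\Box(h)\]
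so that
\[[b_h,[b_e,b_f]]=-2\,[[h\otimes1,\Omega'],\Omega']\,\Box(h)\]
Restrict to the subspace of $V\otimes W$ where $\Box(h)=1$. There, $\Omega'$ is diagonalisable and $[h\otimes1,\Omega']=b_h$ is non--zero. The double commutator is therefore non--zero as well.
\end{pf}

\subsection{}\label{pr:no lift}

The main step rests on the relation $[\xi_{i,1},\xi_{i,2}]=0$, a form of which is the cubic relation in the minimal presentation of $Y_\hbar(\mathfrak{sl}_2)$ (see \cite{GWX}).

\begin{prop}
There is no $\Delta$--derivation $D$ of degree $-1$ with $\ol{D}=\delta$.
\end{prop}
\begin{pf}
Assume that $D$ exists. If $y\in Y_1$, then $D(y)$ and $\hbar^{-1}(\Delta-\Delta^\op)(y)$ have degree $0$ and agree mod $\hbar$, so they are equal.

Fix $i\in\bfI$, and set $y_0=\xi_{i,1}$ and $y_\pm=x^\pm_{i,1}$. By \ref{ss:Y}(b), $[y_0,[y_+,y_-]]=0$. For $*\in\{0,+,-\}$ and an indeterminate $\lambda$, set $C_*(\lambda)=\Delta(y_*)+\lambda D(y_*)$, and consider the polynomial
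\[p(\lambda)=[C_0(\lambda),[C_+(\lambda),C_-(\lambda)]]\in Y^{\otimes2}[\lambda]\]
Its constant and linear coefficients are the images of $[y_0,[y_+,y_-]]$ under $\Delta$ and $D$, and so vanish. Thus $p(\lambda)=p_2\lambda^2+p_3\lambda^3$.

On the other hand, $\Delta(y_*)^{21}=\Delta(y_*)-\hbar D(y_*)$ and $D(y_*)^{21}=-D(y_*)$. It follows that $p(\lambda)^{21}=p(-\hbar-\lambda)$, so that $p$ also vanishes to second order at $\lambda=-\hbar$. This reads
\[\hbar^2(p_2-\hbar p_3)=0\aand\hbar(3\hbar p_3-2p_2)=0\]
and forces $p_3=0$, since $Y^{\otimes2}$ is torsion--free. However,
\[p_3=[D(y_0),[D(y_+),D(y_-)]]=[b(t_i),[b(x_i^+),b(x_i^-)]]\]
which contradicts Lemma \ref{le:triple}.
\end{pf}

\subsection{Proof of (1)}

We argue by induction on $d$, the case $d<-1$ being trivial. By Corollary \ref{co:H1}, we may subtract from $D$ a map $[\Delta(\cdot),m]$, with $m\in(I\otimes I)_d$, and assume that $\ol{D}=c\,\delta_{d+1}$ for some $c\in\C$.

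By \ref{ss:Y}(d), the operation $D\mapsto\Box(\partial)\circ D-D\circ\partial$ preserves $\Delta$--derivations, and lowers their degree by one. On reductions, it maps $\delta_n$ to $2n\,\delta_{n-1}$. Applying it $d+1$ times gives a $\Delta$--derivation of degree $-1$ with reduction $2^{d+1}(d+1)!\,c\,\delta$. By Proposition \ref{pr:no lift}, $c=0$. Thus $D=\hbar D'$, where $D'$ has degree $d-1$ and takes values in $I\otimes I$, and the inductive hypothesis applies to $D'$.

\subsection{Proof of (2)}\label{ss:der 2}

By Corollary \ref{co:H1}, we may assume that $\ol{D}=c\,u^{d+1}\partial_u$. If $d=-1$, then $\hbar^{-1}(D-c\,\partial)$ is a derivation of degree $-2$, and $D=c\,\partial$. If $d\geq0$, it suffices by induction to prove that $c=0$.

Suppose not. A multiple $E$ of $\ad(\partial)^d(D)$ then has degree $0$ and reduction $u\partial_u$. Note that $\eps\circ E=0$, since this map satisfies the Leibniz rule and the generators of $Y$ are commutators. It follows that
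\[\hbar^{-1}\left(\Delta\circ E-\Box(E)\circ\Delta\right)\]
is a $\Delta$--derivation of degree $-1$ with values in $I\otimes I$. It vanishes by (1). Hence $E$ is a coderivation for $\Delta$ and $\Delta^\op$, and $\delta\circ\ol{E}=\Box(\ol{E})\circ\delta$. Evaluating on $xu$ gives $[x\otimes1,\Omega]=0$ for all $x\in\g$, which is false.

\section{Construction of the twist}\label{se:twist}

In this section, we prove Theorem \ref{th:main}, with the exception of (4), and the uniqueness of $\Phi$.

\subsection{}\label{le:centraliser}

Let $\Delta^{(n)}:Y\to Y^{\otimes n}$ be the iterated coproduct, with $\Delta^{(1)}=\id$.

\begin{lem}
An element of $\wh{Y^{\otimes n}}$ which commutes with $\Delta^{(n)}(Y)$ mod $\hbar$ is a scalar mod $\hbar$. If it commutes with $\Delta^{(n)}(Y)$, it lies in $\C[[\hbar]]$.
\end{lem}
\begin{pf}
The first claim is Corollary \ref{co:H1}(1), applied to each homogeneous component. For the second, subtract a scalar, divide by $\hbar$ and iterate.
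\end{pf}

\subsection{The transported coproduct}\label{le:transport}

\begin{lem}
There is a unique filtered homomorphism $\Delta':\wh{Y}\to\Ytwo$ such that $\Delta'\circ\Phi=(\Phi\otimes\Phi)\circ\Delta_U$. It is coassociative with counit $\eps$, satisfies $\Delta'\circ\partial=\Box(\partial)\circ\Delta'$, and is congruent to $\Delta$ mod $\hbar$. Moreover, if $y\in Y$ reduces to $X\in\ga$, then
\begin{equation}\label{eq:cobracket}
\hbar^{-1}(\Delta'-\Delta'^{\,\op})(y)=\delta(X)+X\cdot\rho\mod\hbar
\end{equation}
\end{lem}
\begin{pf}
The reduction of $\Phi$ is induced by a map of Lie algebras, so that $(\Phi\otimes\Phi)\circ\Delta_U\equiv\Delta\circ\Phi$ mod $\hbar$. In particular, $(\Phi\otimes\Phi)\circ\Delta_U$ maps $\K$ to $\Ytwo_{\geq1}$, and $\K^m$ to $\Ytwo_{\geq m}$. Theorem \ref{th:GTL} then gives the existence and uniqueness of $\Delta'$.

The next four properties hold on $\Phi(\U)$ by \ref{ss:U}, Lemma \ref{le:equivariance} and the above congruence, and extend by density. Finally, both sides of \eqref{eq:cobracket} make sense for $X\in\g[[u]]$, and are continuous in $X$. By \eqref{eq:r}--\eqref{eq:rho} they agree on the elements $xe^{ku}$, whose span is dense.
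\end{pf}

\subsection{}\label{le:leading}

Write the restriction of $\Delta'$ to $Y$ as $\sum_{d\geq0}\Delta'_d$, where $\Delta'_d$ is homogeneous of degree $d$. Since $\Delta$ and $\Delta'$ have the same counit, $\Delta'-\Delta$ takes values in the closure $\wh{I\otimes I}$ of $I\otimes I$.

\begin{lem}
$\Delta'_0=\Delta$.
\end{lem}
\begin{pf}
The maps $\Delta'_0$ and $\Delta$ are algebra homomorphisms which agree mod $\hbar$. The reduction of $\hbar^{-1}(\Delta'_0-\Delta)$ is therefore a cocycle $\ga\to\ol{I}\otimes\ol{I}$ of degree $-1$, and equals $c\,\delta$ for some $c\in\C$ by Corollary \ref{co:H1}. The term $X\cdot\rho$ in \eqref{eq:cobracket} does not lower the degree, so the part of degree $-1$ of that identity reads $(1+2c)\,\delta=\delta$. Hence $c=0$, and $\Delta'_0-\Delta$ is divisible by $\hbar^2$. It then vanishes on $Y_0$ and $Y_1$, which generate $Y$.
\end{pf}

\subsection{Existence and uniqueness of $J$}

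Let $d\geq1$, and let $F:Y\to\Ytwo$ be a homomorphism of the form
\[F=\Delta+F_d+F_{d+1}+\cdots\]
where each $F_n$ has degree $n$ and values in $I\otimes I$. Then $F_d$ is a $\Delta$--derivation, and Theorem \ref{th:der} gives $m_d\in(I\otimes I)_d$ such that $F_d=[\Delta(\cdot),m_d]$. The homomorphism $\Ad(1+m_d)\circ F$ is of the same form as $F$, with $d$ replaced by $d+1$.

By Lemma \ref{le:leading}, we may start this procedure with $F=\Delta'$ and $d=1$. The product
\[J=(1+m_1)^{-1}(1+m_2)^{-1}\cdots\in1+\wh{I\otimes I}\]
converges, and $\Delta'=\Ad(J)\circ\Delta$. This is \eqref{eq:main}. Since $\Delta'\equiv\Delta$ mod $\hbar$, Lemma \ref{le:centraliser} shows that $J\equiv1$ mod $\hbar$. If $J'$ is another solution of \eqref{eq:main}, then $J^{-1}J'$ commutes with $\Delta(\Phi(\U))$, hence with $\Delta(Y)$. It is therefore a scalar, which is $1$ if $(\eps\otimes\eps)(J')=1$.

\subsection{Proof of (1)--(3) of Theorem \ref{th:main}}

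The counit identities hold because $J-1\in\wh{I\otimes I}$. Set
\[J_L=J_{12}\cdot(\Delta\otimes\id)(J)\aand J_R=J_{23}\cdot(\id\otimes\Delta)(J)\]
The coassociativity of $\Delta'$ reads $\Ad(J_L)\circ\Delta^{(3)}=\Ad(J_R)\circ\Delta^{(3)}$. By Lemma \ref{le:centraliser}, $J_R^{-1}J_L$ is a scalar, and applying $\eps^{\otimes3}$ shows that it is $1$. This proves (1).

Taking $a=H_{i,0}$ in \eqref{eq:main} shows that $J$ has weight zero. Since $\partial$ is a coderivation for both $\Delta$ and $\Ad(J)\circ\Delta$, the element $J^{-1}\cdot\Box(\partial)(J)$ commutes with $\Delta(Y)$. It is a scalar killed by $\eps\otimes\eps$, so that $\Box(\partial)(J)=0$. This proves (2).

Write $J=1+\hbar j$ mod $\hbar^2$. Comparing $\Delta'=\Ad(J)\circ\Delta$ with \eqref{eq:cobracket} gives $X\cdot(j^{21}-j)=X\cdot\rho$ for all $X\in\ga$. The homogeneous components of $j^{21}-j-\rho$ are thus invariant elements of $\ol{I}\otimes\ol{I}$, and vanish by Corollary \ref{co:H1}. This proves (3).

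\subsection{Uniqueness of $\Phi$}\label{th:unique}

If $a\in\hbar\C[[\hbar]]$, then $\tau_a$ is a filtered automorphism of $\wh{Y}$.

\begin{thm}
Let $\Phi':\U\to\wh{Y}$ be a homomorphism of $\C[[\hbar]]$--algebras which is congruent to $\Phi$ mod $\hbar$. Then,
\[\Phi'=\Ad(g)\circ\tau_a\circ\Phi\]
for a unique $a\in\hbar\C[[\hbar]]$ and a unique $g\in1+\hbar\wh{Y}$ such that $\eps(g)=1$.
\end{thm}
\begin{pf}
As in Lemma \ref{le:transport}, $\Phi'=F\circ\Phi$, where $F=\sum_{d\geq0}F_d$ is a filtered endomorphism of $\wh{Y}$ congruent to the identity mod $\hbar$. By Corollary \ref{co:H1}, $\hbar^{-1}(F_0-\id)$ reduces to $c\,\partial_u$ for some $c\in\C$. Then $F_0-\tau_{c\hbar}$ is divisible by $\hbar^2$, and $F_0=\tau_{c\hbar}$ as in Lemma \ref{le:leading}. Composing with $\tau_{-c\hbar}$, we may assume that $F_0=\id$.

If $F=\id+F_d+\cdots$ with $d\geq1$, then $F_d$ is a derivation, and $F_d=c_d\hbar^{d+1}\partial+[\cdot,m_d]$ by Theorem \ref{th:der}. Composing $F$ with $\Ad(1+m_d)\circ\tau_{-c_d\hbar^{d+1}}$ removes this term. Since $\tau_a\circ\Ad(g)=\Ad(\tau_ag)\circ\tau_a$, iteration gives $F=\Ad(g)\circ\tau_a$ with $g\in1+\wh{Y}_{\geq1}$. By Lemma \ref{le:centraliser}, $g\equiv1$ mod $\hbar$, and we may divide $g$ by $\eps(g)$.

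For uniqueness, it suffices to treat the case $\Ad(g)\circ\tau_a=\id$. Assume that $a=\hbar^ka_k$ and $g=1+\hbar^kg_k$ mod $\hbar^{k+1}$, where $k\geq1$. Then $a_k\partial_u+\ad(g_k)=0$ on $\ga$. The part of degree $-1$ of this identity gives $a_k=0$. Thus $g_k$ is a scalar, which is zero since $\eps(g)=1$. By induction, $a=0$ and $g=1$.
\end{pf}

\section{Universal $R$--matrices}\label{se:R}

We prove below part (4) of Theorem \ref{th:main}.

\subsection{}

For a vector space $V$, let $V((s))$ be the space of Laurent series in $s$ with coefficients in $V$. We shall work in the algebra
\[\A=\prod_{N\geq0}(Y^{\otimes2})_N((s))\]
It contains $\Ytwo[[s]]$, and therefore the image of the homomorphism $\tau_s\otimes\id$. Set $\Delta_s=(\tau_s\otimes\id)\circ\Delta$ and $\Delta^\op_s=(\tau_s\otimes\id)\circ\Delta^\op$.

Drinfeld's $R$--matrix is a series $\RY(s)=1+\sum_{N\geq1}\RY_Ns^{-N}$, with $\RY_N\in(Y^{\otimes2})_N$, such that $(\eps\otimes\eps)(\RY(s))=1$ and
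\begin{equation}\label{eq:RY}
\RY(s)\,\Delta_s(y)=\Delta^\op_s(y)\,\RY(s)
\end{equation}
for $y\in Y$. See \cite[Thm. 3]{Dr1}, \cite{GTLW}, and \cite[App. A]{W} for the version over $\C[\hbar]$. It is an invertible element of $\A$. Since \eqref{eq:RY} is homogeneous when $\deg s=1$, it holds in $\A$ for all $y\in\wh{Y}$.

The $R$--matrix of $\U$ is a series $\RU(\zeta)\in1+\hbar\,\U^{\otimes2}[[\zeta^{-1}]]$ such that
\begin{gather}
\RU(\zeta)\cdot(\zeta^\dd\otimes\id)\Delta_U(a)=(\zeta^\dd\otimes\id)\Delta_U^\op(a)\cdot\RU(\zeta)\label{eq:RU1}\\
(\Delta_U\otimes\id)(\RU(\zeta))=\RU_{13}(\zeta)\,\RU_{23}(\zeta)\label{eq:RU2}
\end{gather}
for $a\in\U$ \cite[\S 13]{Dr2}, \cite[\S 4]{FR}. Here, tensor products are $\hbar$--adically completed, and $\zeta^\dd$ takes values in Laurent polynomials in $\zeta$ modulo each power of $\hbar$. By \eqref{eq:RU2}, $(\eps_U\otimes\eps_U)(\RU(\zeta))=1$.

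\subsection{Rationality}\label{pr:rational}

Write
\[R(\zeta)=(\Phi\otimes\Phi)(\RU(\zeta))=\sum_{N\geq0}R_N(\zeta),\qquad R_N(\zeta)\in(Y^{\otimes2})_N[[\zeta^{-1}]]\]
Call a series with coefficients in $V$ \emph{rational} if it is the expansion at $\zeta=\infty$ of an element of $V\otimes\C[\zeta^{\pm1},(\zeta-1)^{-1}]$. The following proof is modelled on that of the uniqueness of $\RY(s)$ in \cite[App. B]{GTLW}.

\begin{prop}
Each $R_N(\zeta)$ is rational.
\end{prop}
\begin{pf}
We have $R_0=1$. Let $N\geq1$, and assume that $R_M$ is rational for $M<N$. By \eqref{eq:RU2}, $(\Delta'\otimes\id)(R)=R_{13}R_{23}$. Taking the part of degree $N$, and using Lemma \ref{le:leading}, shows that
\[(\Delta\otimes\id)(R_N)-(R_N)_{13}-(R_N)_{23}\]
is rational. Next, apply $\Phi\otimes\Phi$ to \eqref{eq:RU1}, with $a$ a lift of $xz^k$. The images of $(\zeta^\dd\otimes\id)\Delta_U(a)$ and $(\zeta^\dd\otimes\id)\Delta^\op_U(a)$ both have $\zeta^kx\otimes1+1\otimes x$ as their component of degree $0$, and their other components are Laurent polynomials in $\zeta$. Hence $[\zeta^kx\otimes1+1\otimes x,R_N]$ is rational. Subtracting the cases $k=1$ and $k=0$, and dividing by $\zeta-1$, we find that $[x\otimes1,R_N]$ is rational for all $x\in\g$.

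Thus $(L\otimes\id)(R_N)$ is rational, where
\[L:Y\to Y^{\otimes2}\oplus\operatorname{Hom}_\C(\g,Y),\qquad L(y)=\left(\Delta(y)-\Box(y),[\cdot,y]\right)\]
The map $L$ is injective. Indeed, a non--zero element of its kernel, divided by the largest possible power of $\hbar$, would reduce to a non--zero $\g$--invariant element of $\ga$. Since $Y$ is free over $\C[\hbar]$, $L\otimes\id$ is injective too, and has a $\C$--linear left inverse. Applying it to the coefficients of $(L\otimes\id)(R_N)$ shows that $R_N$ is rational.
\end{pf}

\subsection{Proof of (4) of Theorem \ref{th:main}}

By Proposition \ref{pr:rational}, the substitution $\zeta=e^s$ defines an element $R(e^s)\in\A$. In each degree, the image of \eqref{eq:RU1} under $\Phi\otimes\Phi$ is an identity of rational functions, in which the same substitution can be made. Since $\Phi\circ e^{s\dd}=\tau_s\circ\Phi$ by Lemma \ref{le:equivariance}, we obtain
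\[R(e^s)\cdot(\tau_s\otimes\id)\Delta'(y)=(\tau_s\otimes\id)\Delta'^{\,\op}(y)\cdot R(e^s)\]
for $y\in\Phi(\U)$. Now $\Delta'=\Ad(J)\circ\Delta$, and $(\tau_s\otimes\id)(J^{21})=J(-s)^{21}$ by (2) of Theorem \ref{th:main}. It follows from \eqref{eq:RY} that
\[Z=\RY(s)^{-1}\cdot\left(J(-s)^{21}\right)^{-1}\cdot R(e^s)\cdot J(s)\in\A\]
commutes with $\Delta_s(\Phi(\U))$. Moreover, $(\eps\otimes\eps)(Z)=1$. We must show that $Z=1$.

If not, divide $Z-1$ by the largest possible power of $\hbar$, and reduce mod $\hbar$. This gives a non--zero element of $\prod_N(U\ga^{\otimes2})_N((s))$ which is killed by $\eps\otimes\eps$, and commutes with
\[xe^{n(u+s)}\otimes1+1\otimes xe^{nu}\qquad(x\in\g,\ n\in\N)\]
It has a non--zero component in some $S^p\ga\otimes S^{p'}\ga$, with $k=p+p'\geq1$. This component is an element of $\g^{\otimes k}\otimes A$, where $A=\C((s))[[u_1,\ldots,u_k]]$. It is invariant under the action of $\g[z]$ defined in \ref{le:poles}, with $z_j=e^{u_j+s}$ for $j\leq p$ and $z_j=e^{u_j}$ for $j>p$. This contradicts Lemma \ref{le:poles}, and completes the proof of Theorem \ref{th:main}.

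\subsection{The semisimple case}\label{ss:semisimple}

If $\g$ is a direct sum of simple Lie algebras, then $Y$, $\U$, $\Phi$, the coproducts and the $R$--matrices are the (completed) tensor products of those of the summands. The product of the corresponding twists therefore has all the properties listed in Theorem \ref{th:main}. It is unique because Corollary \ref{co:H1}(1), and with it Lemma \ref{le:centraliser}, passes to direct sums.

\section{Finite--dimensional representations}\label{se:cat}

This section contains the proof of Theorem \ref{th:cat}.

\subsection{}

Recall that \fd simple modules over the Yangian, and type 1 simple modules over $U_q(L\g)$, are classified by the eigenvalues
\[\prod_p\frac{w+d_i\hbar-a_{i,p}}{w-a_{i,p}}\aand\prod_p\frac{q_iz-q_i^{-1}A_{i,p}}{z-A_{i,p}}\]
of the commuting fields $\xi_i(w)$ and $\psi_i(z)$ on their highest weight vectors \cite[Ch. 12]{CP}. The $a_{i,p}$, and the $A_{i,p}\neq0$, are arbitrary. They are the roots of the Drinfeld polynomials, in the convention of \cite[\S 4.3]{GTL1}. By the theory of $q$--characters \cite{FM}, $\CC_q$ is closed under tensor products.

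Set $O_m=\C[[\hbar^{1/m}]]$, and let $\FF=\bigcup_m\C((\hbar^{1/m}))$ be the field of Puiseux series. It is algebraically closed, has the cardinality of $\C$, and $e^{\hbar/2}\in\FF$ is transcendental over $\Q$. If $q\in\C$ is transcendental, we may therefore choose a field isomorphism $\FF\cong\C$ which maps $e^{\hbar/2}$ to $q$.

The Hopf algebras $U_q(L\g)$ and $Y/(\hbar-1)Y$ are defined over $\Q(q)$ and $\Q$. This isomorphism thus identifies $\CC_q$ with the corresponding category of modules over the quantum loop algebra $U_\FF$ with ground field $\FF$ and parameter $e^{\hbar/2}$. After rescaling the generators of degree $r$ by $\hbar^r$, it also identifies $\CC_Y$ with the category of \fd modules over $Y_\FF=Y\otimes_{\C[\hbar]}\FF$ whose composition factors have roots in $\frac{\hbar}{2}\Z$. We work over $\FF$ from now on.

\subsection{Admissible modules}\label{le:admissible}

A \emph{lattice} in a \fd $\FF$--vector space is the $O_m$--span of a basis, for some $m$. We may replace $m$ by a multiple whenever convenient.

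Call a $Y_\FF$--module \emph{admissible} if it has a $Y$--stable lattice $L$ such that the ideal $Y_{\geq1}$ acts nilpotently on $L/\hbar L$. On a type 1 module over $U_\FF$, the weight decomposition defines operators $H_a$, and a lattice $L$ stable under all $E_a,F_a,H_a$ is a $\U$--module. Call the module \emph{admissible} if it has such a lattice, with $\K$ acting nilpotently on $L/\hbar L$.

\begin{lem}
In both cases, admissible modules are closed under subquotients and extensions.
\end{lem}
\begin{pf}
Consider an exact sequence $0\to V'\to V\to V''\to0$. If $L\subset V$ is a lattice as above, and $m$ is sufficiently divisible, then $L\cap V'$ and the image of $L$ in $V''$ are lattices of the same kind.

Conversely, let $L'\subset V'$ and $L''\subset V''$ be such lattices, and split the sequence as vector spaces. Both $Y$ and $\U$ have finitely many (topological) generators. For $n$ large, $\hbar^{-n}L'\oplus L''$ is stable under these. It is an extension of $L''$ by $L'$, and so satisfies the nilpotency condition.
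\end{pf}

\subsection{}\label{pr:admissible}

\begin{prop}
Pull--back by $\Phi$ is a tensor equivalence between the categories of admissible modules over $Y_\FF$ and $U_\FF$. A module and its pull--back have the same submodules and weight spaces.
\end{prop}
\begin{pf}
The nilpotency conditions state that the action of $Y$, or of $\U$, on $L$ extends continuously to $\wh{Y}$, or to $\wh{\U}$. By Theorem \ref{th:GTL}, $\Phi$ identifies these two kinds of actions. Since $\Phi(H_{i,0})$ is the simple coroot $d_i^{-1}t_i\in\g$, weight spaces are preserved, and pull--backs are of type 1.

A linear map between admissible modules preserves lattices after multiplication by a power of $\hbar$. By density, it commutes with $Y$ if and only if it commutes with $\wh{Y}$, if and only if it commutes with $\Phi(\U)$. Hence $\Phi^*$ does not depend on the choice of lattices, and is an equivalence. The same argument, applied to the intersection of a subspace with $L$, gives the statement on submodules.

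If $L_1\subset V_1$ and $L_2\subset V_2$ are lattices as above, $\Ytwo$ acts continuously on $L_1\otimes_{O_m}L_2$. In particular, $V_1\otimes V_2$ is admissible. By \eqref{eq:main}, $J$ defines a natural isomorphism
\[\Phi^*(V_1\otimes V_2)\longrightarrow\Phi^*(V_1)\otimes\Phi^*(V_2)\]
which is a tensor structure by (1) of Theorem \ref{th:main}.
\end{pf}

\subsection{Proof of Theorem \ref{th:cat}}

Let $V$ be the complex simple module over $Y/(\hbar-1)Y$ with roots $a_{i,p}\in\frac12\Z$. Let $y\in Y_d$ act on $V[[\hbar]]$ as $\hbar^d$ times the operator which it defines on $V$. Then $Y_{\geq1}$ acts by zero mod $\hbar$, and $V\otimes_\C\FF$ is the simple $Y_\FF$--module with roots $\hbar a_{i,p}$. Thus, every simple object of $\CC_Y$ is admissible.

The pull--back of this module is simple by Proposition \ref{pr:admissible}. By Theorem \ref{th:GTL}, its roots are $e^{\hbar a_{i,p}}=q^{2a_{i,p}}$. Hence $\Phi^*$ gives a bijection between the simple objects of $\CC_Y$ and those of $\CC_q$, and the latter are admissible too.

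By Lemma \ref{le:admissible}, all objects of $\CC_Y$ and $\CC_q$ are admissible. The equivalence of Proposition \ref{pr:admissible} matches composition factors, and therefore restricts to an equivalence $\CC_Y\to\CC_q$. Since $\CC_q$ is closed under tensor products, so is $\CC_Y$, and the restriction is a tensor equivalence which preserves weight spaces.

\begin{thebibliography}{99}

\bibitem{AMSZ} R. Abedin, S. Maximov, A. Stolin, E. Zelmanov, \emph{Topological Lie bialgebra structures and their classification over $\g[[x]]$}, arXiv:2203.01105.

\bibitem{Beck} J. Beck, \emph{Braid group action and quantum affine algebras}, Comm. Math. Phys. \textbf{165} (1994), 555--568.

\bibitem{CP} V. Chari, A. Pressley, \emph{A guide to quantum groups}, Cambridge University Press, 1994.

\bibitem{Dr1} V. G. Drinfeld, \emph{Hopf algebras and the quantum Yang--Baxter equation}, Soviet Math. Dokl. \textbf{32} (1985), 254--258.

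\bibitem{Dr2} V. G. Drinfeld, \emph{Quantum groups}, Proceedings of the ICM (Berkeley, 1986), 798--820.

\bibitem{Dr3} V. G. Drinfeld, \emph{A new realization of Yangians and quantized affine algebras}, Soviet Math. Dokl. \textbf{36} (1988), 212--216.

\bibitem{FiM} A. Fialowski, F. Malikov, \emph{Extensions of modules over loop algebras}, Amer. J. Math. \textbf{116} (1994), 1265--1281.

\bibitem{FM} E. Frenkel, E. Mukhin, \emph{Combinatorics of $q$--characters of finite--dimensional representations of quantum affine algebras}, Comm. Math. Phys. \textbf{216} (2001), 23--57.

\bibitem{FR} I. Frenkel, N. Reshetikhin, \emph{Quantum affine algebras and holonomic difference equations}, Comm. Math. Phys. \textbf{146} (1992), 1--60.

\bibitem{GTL1} S. Gautam, V. Toledano Laredo, \emph{Yangians and quantum loop algebras}, Selecta Math. (N.S.) \textbf{19} (2013), 271--336; arXiv:1012.3687.

\bibitem{GTL2} S. Gautam, V. Toledano Laredo, \emph{Yangians, quantum loop algebras, and abelian difference equations}, J. Amer. Math. Soc. \textbf{29} (2016), 775--824.

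\bibitem{GTL3} S. Gautam, V. Toledano Laredo, \emph{Meromorphic tensor equivalence for Yangians and quantum loop algebras}, Publ. Math. IH\'ES \textbf{125} (2017), 267--337; arXiv:1403.5251.

\bibitem{GTLW} S. Gautam, V. Toledano Laredo, C. Wendlandt, \emph{The meromorphic $R$--matrix of the Yangian}, Progr. Math. \textbf{340} (2021), 201--269; arXiv:1907.03525.

\bibitem{GWX} S. Gautam, C. Wendlandt, S. Xu, \emph{On the uniqueness of Yangians}, arXiv:2506.21904.

\bibitem{GNW} N. Guay, H. Nakajima, C. Wendlandt, \emph{Coproduct for Yangians of affine Kac--Moody algebras}, Adv. Math. \textbf{338} (2018), 865--911.

\bibitem{Hal} G. Halbout, \emph{Formality theorem for Lie bialgebras and quantization of twists and coboundary $r$--matrices}, Adv. Math. \textbf{207} (2006), 617--633.

\bibitem{Ko} R. Kodera, \emph{Extensions between finite--dimensional simple modules over a generalized current Lie algebra}, Transform. Groups \textbf{15} (2010), 371--388.

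\bibitem{Lev} S. Z. Levendorskii, \emph{On PBW bases for Yangians}, Lett. Math. Phys. \textbf{27} (1993), 37--42.

\bibitem{W} C. Wendlandt, \emph{The restricted quantum double of the Yangian}, arXiv:2204.00983.

\end{thebibliography}

\end{document}
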